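# Quantum computation with a constant fraction of adversarial faults and constant space overhead

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that universal quantum computation is possible while an adversary corrupts a constant fraction of all qubits at every time step. For every $\eta>0$ there is an $\varepsilon>0$ such that any circuit with $K$ qubits and depth $T$ can be run on $N\le(1+\eta)K$ qubits, in depth $T\exp(O((\log\log K)^2))$, with zero error, although $\varepsilon N$ qubits are attacked in each step. The classical control is assumed reliable. It is deterministic and runs in polynomial time. The best previous tolerance was $N^{1-o(1)}$ faults per step, with polynomial space overhead.

## 1. Introduction

### Previous results

The distance of a code measures how many worst-case errors it survives. Panteleev and Kalachev [1] introduced lifted products and obtained quantum LDPC codes of length $N$ and distance $\Theta(N/\log N)$. They asked whether a noncommutative version has linear distance. It does [2, 3], and the resulting codes give a memory that survives $\Omega(N)$ adversarial faults in every time step [4]. Good quantum LDPC codes can now also be locally testable ([6, 7], building on [5]) and can carry linearly many transversal non-Clifford gates [8].

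We ask for the same worst-case protection throughout a universal computation. The threshold theorem [9] assumes that faults are spread out, as they are under random noise. For such noise, constant space overhead is possible [10, 11], with quasi-polylogarithmic [12] and even nearly logarithmic [13] time overhead.

For adversarial faults, the best result known to us is due to Breuckmann, Golowich and Vazirani [14]. They tolerate $N^{1-o(1)}$ faults per step, using $N=\mathrm{poly}(K)$ qudits and depth $TK^{o(1)}$.

### Model and result

There are $N$ qubits, initially in state $|0\rangle$. In each step a classical controller chooses operations on disjoint sets of qubits from

$$X,\ Z,\ H,\ \mathrm{CNOT},\ \mathrm{SWAP},\ \text{Toffoli},\ \text{computational-basis measurement}.$$

These operations are universal [15]. The choice may depend on earlier outcomes. There is no geometric constraint. As in [10], the controller is reliable and its running time is not counted in the quantum depth.

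Before and after every step, an adversary applies an arbitrary operation to its own quantum memory and at most $\varepsilon N$ qubits. It is computationally unbounded, knows the program, sees all outcomes, and may choose new qubits each time. Faulty gates and false measurement outcomes are special cases.

**Theorem 1.** For every $\eta>0$ there is an $\varepsilon>0$ with the following property. Let $U$ be a unitary circuit of depth $T\ge1$ on $K\ge4$ qubits, made of the gates above. There is a program on $N\le(1+\eta)K$ qubits, with

$$T\exp\big(O((\log\log K)^2)\big)$$

steps and a deterministic controller running in time $\mathrm{poly}(K,T)$, such that against every adversary:

1. a fixed decoding map takes the final state exactly to $U|0^K\rangle$;
2. measuring the final state and applying a polynomial-time function gives exactly the output distribution of $U$.

The number of tolerated faults is optimal up to a constant factor, and the rate is arbitrarily close to one. Neither depends on $T$. The constant is small: the proof gives $\varepsilon=\exp(-O(1/\eta))$ as $\eta\to0$. The proof relies on the reliable controller, and we make no claim about the quantum PCP conjecture.

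### Idea of the proof

Concatenation loses adversarial tolerance at every level. Relative distances multiply, and a slow gadget gives the adversary many turns. We recover this loss at every level.

Qubits are grouped into sites indexed by a finite group. Each site is simulated by a committee whose members sit on smaller sites, chosen by a walk on an expanding Cayley graph. Then only a tiny fraction of the committees see much more than the average fault rate.

The difficulty is that members must communicate, and a committee loses this protection if it ever gathers in one place. We use the mechanism behind noncommutative lifted products [2, 19]: left and right multiplication commute, and each expands on the whole group. A committee can gather on the left while it stays spread out on the right, and conversely. The resulting machine has the same form as the one it simulates, so we can recurse until the sites have constant size.

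Several ingredients are borrowed. Committees and expander amplification come from Bracha [16] and Alon, Edmonds and Luby [17]. Alternating amplification with alphabet reduction follows Dinur [18]. We also use packed secret sharing with permutation networks [20], polynomial codes [9], teleported error correction [21], concatenation with rates tending to one [12], and state preparation with locally testable codes [13].

## 2. Machines and simulations

A *machine* consists of a set of qubits, a set of allowed rounds, and, for each round, a collection of *admissible* sets of qubits. A round is either a *gate round*, which applies operations from our list to disjoint qubits, or a *move*, which permutes the qubits.

A *program* chooses each round as a function of earlier outcomes. Once all outcomes are fixed, round $j$ is a nonzero linear operator $A_j$. A *branch* of a program $P$ of length $T$ is a vector

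$$E_TA_TE_T'\cdots E_1A_1E_1'|0\cdots0\rangle .$$

Here the outcomes are arbitrary, and each *fault* $E_j,E_j'$ is an operator supported on a set admissible for round $j$. Let $\mathrm{Out}(P)$ be the linear span of all branches. By linearity it is enough to consider Pauli faults.

**Definition.** A machine $\mathcal A$ *simulates* a machine $\mathcal B$ with slowdown $\tau$ if there is an isometry $D:\mathcal H_{\mathcal A}\to\mathcal H_{\mathcal B}\otimes\mathcal J$, for some space $\mathcal J$, with two properties.

- Every program $P$ of length $T\ge1$ on $\mathcal B$ has a counterpart $P'$ of length at most $\tau T$ on $\mathcal A$ with $D\,\mathrm{Out}(P')\subseteq\mathrm{Out}(P)\otimes\mathcal J$. The controller of $P'$ runs that of $P$ once, and otherwise spends polynomial time per round.
- For every basis state, $D|y\rangle\in|\mathrm{dec}(y)\rangle\otimes\mathcal J$, where $\mathrm{dec}$ is computable in polynomial time.

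Simulations compose. Slowdowns multiply and controller times add. We often use the fact that a permutation is a product of two involutions, and so takes two layers of SWAP gates.

### The groups

Let $\Gamma(2^a)$ be the kernel of $\mathrm{SL}_3(\mathbb Z)\to\mathrm{SL}_3(\mathbb Z/2^a)$, and put $\Gamma=\Gamma(2)$. The group $\Gamma(2^a)/\Gamma(2^{a+1})$ is an elementary abelian 2-group and is central in $\Gamma/\Gamma(2^{a+1})$. Refining this filtration gives explicit quotients of $\Gamma$,

$$1=G_0\leftarrow G_1\leftarrow G_2\leftarrow\cdots,\qquad |G_i|=2^i .$$

Fix a symmetric generating multiset $\Sigma$ of $\Gamma$ whose size is a power of two and at least half of whose elements are the identity. Since $\Gamma$ has property (T), its finite quotients are expanders [22, Chapter 3]. Thus there is a $\lambda<1$ such that, on every $G_i$, averaging over left or right multiplication by $\Sigma$ has norm at most $\lambda$ on functions of mean zero.

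### The two machines

The **site machine** $\mathsf M(G,q,\theta)$ has qubits $G\times[q]$. The sets $\{g\}\times[q]$ are its *sites*.

- In a gate round, every operation lies inside a site. Operations may differ from site to site.
- The moves are *shifts*. For some $J\subseteq[q]$ and $s\in G$, a left shift sends $(g,j)$ to $(sg,j)$ for all $g$ and all $j\in J$. A right shift uses $gs$ instead.
- A set is admissible if it meets at most $\theta|G|$ sites.

The **committee machine** $\mathsf C(G,n,w,\delta,\varphi)$ has qubits $(x,i,j)\in G\times[n]\times[w]$. Fixing $x$ gives a *committee*. Fixing $(x,i)$ gives a *member*, with $w$ qubits. Fixing $(x,j)$ gives a *slot*, with one qubit from each member.

- In a gate round, every operation lies inside a member.
- A shift multiplies $x$ on the left or right by some $s$, for all $j$ in a chosen set.
- A *shuffle* is any move that preserves each slot.
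- A set is admissible if, apart from at most $\varphi|G|$ *exceptional* committees, it meets each slot in at most $\delta n$ qubits. For a gate round it must also meet at most $\delta n$ members of each nonexceptional committee.

Each kind of machine simulates the other.

**Proposition 2 (coding).** There are constants $c,c_0>0$ such that the following holds for all large $q$, with $L=\lceil\log_2q\rceil$. There are a power of two $n\in[q^{c_0},q^{1/3}]$ and an integer $w$ with $q\le nw\le(1+c/L)q$ such that, for all $G$ and $\theta$, the machine $\mathsf C(G,n,w,L^{-c},\theta L^{-c})$ simulates $\mathsf M(G,q,\theta)$ with slowdown $L^c$.

**Proposition 3 (spreading).** Let $\pi:G'\to G$ be a map in the tower, with kernel of size $\kappa$. Let $\ell,w,L$ be positive integers, and put

$$\Delta=|\Sigma|^\ell,\qquad n=\kappa\Delta^2,\qquad q'=\Delta^2\big(w+2\lceil w/L\rceil\big).$$

Suppose $L\ge\log_2n$ and $\theta'>0$. Then $\mathsf M(G',q',\theta')$ simulates $\mathsf C(G,n,w,\delta,\varphi)$ with slowdown $O(L^2)$, where

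$$\delta=O(L^2\theta'),\qquad \varphi=O(L^2\lambda^{2\ell}/\theta').$$

## 3. Proof of Theorem 1

Put $\theta(q)=(\log_2q)^{-c-3}$. Given $G$ and a large $q$, take $n,w,L$ from Proposition 2. Let $\ell$ be largest with $\Delta=|\Sigma|^\ell\le n^{1/3}$. Then $\kappa=n/\Delta^2$ is a power of two in $[n^{1/3},n]$. Take $G'$ of order $\kappa|G|$, and $q'$ as in Proposition 3. For an absolute constant $\gamma>0$,

$$q^{2/3}\le q'\le q^{1-\gamma},\qquad |G'|q'\le\big(1+O(1/L)\big)|G|q. \tag{1}$$

With $\theta'=\theta(q')=\Theta(L^{-c-3})$, Proposition 3 gives, for large $q$,

$$\delta=O(L^{-c-1})\le L^{-c},\qquad \varphi=q^{-\Omega(1)}\le\theta(q)L^{-c}.$$

Hence **$\mathsf M(G',q',\theta(q'))$ simulates $\mathsf M(G,q,\theta(q))$**, with slowdown $L^{O(1)}$. The sites have become smaller, and the tolerated fraction of faulty sites has gone up.

Start from $\mathsf M(G_0,K,\theta(K))$, and repeat until the site size is below a large constant $q_*$. By (1), the logarithms of the site sizes decrease geometrically. There are therefore $O(\log\log K)$ levels, and the total slowdown is $\exp(O((\log\log K)^2))$. The sum of $1/L$ over all levels is $O(1/\log q_*)$. Choosing $q_*$ large in terms of $\eta$ gives $N\le(1+\eta)K$.

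Run the last machine $\mathsf M(G,q,\theta(q))$ physically, using two SWAP steps for each shift. Commute the faults between these steps to the end of the round. Every fault then acts on at most $3\varepsilon N\le3\varepsilon q_*|G|$ qubits. It is admissible if $\varepsilon=\theta(q_*)/(3q_*)$.

The first machine has one site, and $\theta(K)<1$, so it has no faults. The program $P$ that runs $U$ on it has $\mathrm{Out}(P)=\mathbb C\,U|0^K\rangle$. The physical program $P'$ therefore satisfies

$$D\,\mathrm{Out}(P')\subseteq U|0^K\rangle\otimes\mathcal J .$$

Expand any adversary in Kraus operators and in a basis of its memory. The resulting vectors are sums of branches, so the final density matrix is supported on $\mathrm{Out}(P')$. This proves part 1.

By the second property of $D$, measuring $y$ and computing $\mathrm{dec}(y)$ is the same measurement as applying $D$ and measuring the first factor. This proves part 2. ∎

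## 4. Proof of Proposition 3

### Layout

Index the members of committee $x$ by triples $(a,u,b)$ with $a,b\in\Sigma^\ell$ and $u\in\pi^{-1}(x)$. Words are evaluated in $G'$. Divide each site into $\Delta^2$ compartments, indexed by $(a,b)$. A compartment has $w$ data qubits and two buffers of $\lceil w/L\rceil$ qubits.

In the *right position*, member $(a,u,b)$ occupies compartment $(a,b)$ of site $ub$. In the *left position*, it occupies that compartment of site $au$. Each simulated round starts and ends in the right position. The isometry $D$ relabels the data qubits and puts the buffers in $\mathcal J$.

To change position, first multiply on the left by the letters of $a$, one at a time, reaching $aub$. Then remove the letters of $b$. For each place in the word and each letter of $\Sigma$, one shift serves all compartments with that letter in that place. So a change of position takes $2\ell|\Sigma|$ rounds. At every moment, all members are located according to one of the two formulas

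$$a'ub\quad\text{or}\quad aub', \tag{2}$$

where $a'$ depends only on $a$, and $b'$ only on $b$.

### Implementing the rounds

*Gate rounds* are executed directly, in the right position.

*Shuffles.* By König's edge-colouring theorem, every permutation of a product of two sets is a product of three permutations, changing only the first, the second and the first coordinate respectively. Apply this twice to each slot. A shuffle becomes five shuffles, each changing just one of $a,u,b$.

To change $a$, use the right position. The members concerned share a site, so two SWAP rounds suffice. To change $b$, use the left position.

To change $u$, use the right position and a Beneš network. Take a chain $1=N_0<\dots<N_h=\ker\pi$ of normal subgroups of $G'$ with successive indices two, and choose $s_j\in N_j\setminus N_{j-1}$. Each coset of $N_j$ consists of two cosets of $N_{j-1}$, and $u\mapsto s_ju$ matches the first half with the second.

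Any permutation of this coset factors into swaps along matching edges, a permutation preserving the two halves, and further swaps along matching edges. To see this, join two items if their sources are matched, and also if their destinations are matched. The resulting graph is a union of even cycles. Two-colour it and send each colour through one half. By recursion we need at most $2h\le2L$ stages, each swapping selected pairs $u,s_ju$ for a single $j$.

Perform a stage on $\lceil w/L\rceil$ slots at a time. Swap each departing qubit into the first buffer at $u$, or the second buffer at $s_ju$. Shift all first buffers on the left by $s_j$, and all second buffers by $s_j^{-1}$. Then swap the arrivals into the vacated places. This works because $s_j(ub)=(s_ju)b$. In total a shuffle takes $O(L^2)$ rounds.

*Shifts.* For a left shift by $s\in G$, lift $s$ to $\tilde s\in G'$. In the right position, shift the chosen slots on the left by $\tilde s$. Their qubits pass from member $(a,u,b)$ to member $(a,\tilde su,b)$ of the correct committee. A shuffle restores the member numbering. Right shifts are done in the same way in the left position.

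### Faults

Consider a fault on a set $F\subseteq G'$ of density $\mu\le\theta'$. Let $p(x)$ be the fraction of the members of committee $x$ that are currently located in $F$. Let $M$ be the operator that averages over right multiplication by $\Sigma$. In the first case of (2),

$$p(x)=\mathbb E_{u\in\pi^{-1}(x)}\,\mathbb E_a\,(M^\ell1_F)(a'u).$$

Left translations preserve the normalized $L^2$ norm, and averaging does not increase it. Thus

$$\mathbb E_x\,(p(x)-\mu)^2\le\lambda^{2\ell}\mu .$$

The second case of (2) is symmetric. By Chebyshev's inequality, $p(x)\le2\theta'$ for all but a fraction $\lambda^{2\ell}/\theta'$ of the committees. This is the bound needed for a gate round.

A move is implemented by $\tau=O(L^2)$ rounds that only permute qubits. Follow the $n$ qubits of one slot. At every moment they lie in a single committee, and each member holds at most two of them. So a fault hits at most $4\theta'n$ of them, unless that committee has $p(x)>2\theta'$. The slots held by such a committee end the move in at most two committees.

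Commute all $2\tau$ Pauli faults to the end. Their product is a buffer operator times a data fault that is admissible for

$$\delta=8\tau\theta',\qquad \varphi=4\tau\lambda^{2\ell}/\theta'. \qquad ∎$$

## 5. Proof of Proposition 2

We need good quantum locally testable codes in the following algorithmic form. Section 6 derives it from [7].

**Proposition 4.** There are a constant $\beta>0$ and a polynomial-time computable infinite family of binary CSS codes, with consecutive lengths polynomially related, having these properties. The code of length $m$ has $\Omega(m)$ logical qubits and $O(m)$ checks, with bounded row and column weights. For each check matrix $B\in\{H_X,H_Z\}$, the following can be done in polynomial time.

- **(Decode)** Given $Be$ with $|e|\le\beta m$, find $e$ up to a stabilizer.
- **(Prepare)** Given $Bx+e$, with $x$ arbitrary and $|e|\le\beta m$, find $x'$ such that $x+x'$ is within distance $O(|e|)$ of $\ker B$.

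Choose such a code with length $m\in[q^{c_0},q^{1/4}]$ and $k_0=\Omega(m)$ logical qubits. Let $n=\Theta(m)$ be the least power of two that is at least $m$ and at least the number of checks.

Put $\delta=L^{-c}$, with $c$ to be fixed at the end. The notation $\tilde O$ hides powers of $L$ whose exponents **do not depend on $c$**. Whenever a classical decoder fails, the controller continues with a default answer.

In Sections 5.1–5.4 we consider one committee during rounds in which it is not exceptional. Workspace is reset, by measurement and a conditional $X$, before use. Its previous state is therefore irrelevant.

### 5.1 Blocks and codes

Let $\mathbb F$ be the field of order $2n=2^f$. Identify it with $\mathbb F_2^f$ by a self-dual basis. Assign distinct field elements to the $n$ members, and let $\Lambda$ be a set of $n/8$ other field elements. A *block* consists of $f$ slots. It holds a word of $\mathbb F^n$, with one symbol at each member.

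A procedure is correct *with $e$ errors per block* if, for fixed outcomes and faults, its operator is a linear combination of operators of this form: the ideal operator, followed by Paulis on at most $e$ symbols of each block, tensored with a workspace operator. This meaning is unchanged when the input is entangled with other systems.

Binary subspaces $S\subset W\subseteq\mathbb F^n$, with a basis of $W/S$, define a CSS code. Its state $|\bar v\rangle$ is the uniform superposition over the coset labelled $v$. Let $P_d$ be the polynomials of degree less than $d$, identified with their values at the members. Put $t=\lceil n/L\rceil$. We use the following codes.

- The **memory code** has $S=P_t$ and $W=P_{n-t}$. Its $k=f(n-2t)$ logical bits are the coefficients of degrees $t,\dots,n-t-1$. A block in this code is a *register*.
- For $d\in\{n/4,n/2\}$, the **product code** of degree $d$ has $W=\{p\in P_d:p(\Lambda)\subseteq\mathbb F_2\}$ and $S=\{p\in P_d:p|_\Lambda=0\}$. Its logical bits are the values on $\Lambda$.

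In each case both $W$ and $S^\perp$ lie in generalized Reed–Solomon codes of distance greater than $t$. So fewer than $t/2$ symbol errors can be corrected in polynomial time, in either basis.

Write $\mathrm{enc}(v,r)$ for the linear encoding map, where $r$ parametrizes $S$. Fast interpolation and multipoint evaluation [23, Chapter 10] give it an XOR circuit of size $\tilde O(n)$. Reversing this circuit computes $\mathrm{enc}^{\mathsf T}$.

### 5.2 Resource states

Call a binary subspace $V$ on $\tilde O(1)$ blocks *simple* if it is a coordinate projection of the solution space of a sparse homogeneous linear system in $\tilde O(n)$ variables. Here sparse means that each equation has $O(1)$ variables and each variable occurs $O(1)$ times. An XOR circuit of size $\tilde O(n)$ gives such a system, with one variable per wire and copy gates to bound the fan-out. Let $|V\rangle$ be the uniform superposition over $V$.

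**Lemma 5.** If $V$ is simple, the committee can produce $k_0=\Theta(n)$ copies of $|V\rangle$ in $O(1)$ rounds, using $\tilde O(n)$ slots. *Every* copy has $\tilde O(\delta n)$ errors per block.

*Proof.* Without faults, we could proceed as follows. Prepare $|+\rangle$ for each variable and $|0\rangle$ for each equation. Add the variables into their equations with $O(1)$ CNOT layers. Measure the equations in the $Z$ basis and the non-output variables in the $X$ basis. What remains is $|V\rangle$, up to a Pauli operator that the controller finds by linear algebra.

We run $k_0$ copies of this procedure at once. Replace each qubit by a *row*, meaning a copy of the code of Proposition 4 placed in its own slot and padded to length $n$.

*Preparing rows.* For an encoded $|+\rangle^{\otimes k_0}$, start with $|+\rangle^{\otimes m}$ and measure the $Z$ checks, using ancillas in a second slot. This takes $O(1)$ CNOT layers. Before each layer, a shuffle brings the ancillas to the right members.

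The faults propagate to $O(\delta n)$ qubit errors and $O(\delta n)$ wrong outcomes. Up to those qubit errors, the row is the uniform superposition over a coset $x+\ker H_Z$, and the controller sees $H_Zx+e$ with $|e|=O(\delta n)$. Applying $X^{x'}$, with $x'$ from (Prepare), leaves the desired state with $O(\delta n)$ errors. The state $|0\rangle^{\otimes k_0}$ is prepared dually.

*Running the procedure.* Perform the CNOTs and measurements transversally. Every row has $O(\delta n)\le\beta m/2$ errors, so (Decode) recovers all logical outcomes. The output rows now encode $|V\rangle^{\otimes k_0}$, up to a known Pauli operator and $O(\delta n)$ errors per row.

*Collecting rows.* The output rows come in $\tilde O(1)$ groups of $n$, one group for each slot of $|V\rangle$. Row $i$ of a group is destined for member $i$. Each member $j$ moves its qubit of row $i$ to slot $i+j\bmod n$ of the group. Each slot then contains one qubit of every row, so one shuffle delivers every row to its member.

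The faults in these rounds hit $O(\delta n^2)$ qubits of the group. Hence all but $O(\delta n)$ of its rows arrive with at most $\beta m$ errors.

*Unencoding rows.* This stage uses only gate rounds. Each member measures all checks of its rows and applies the corrections from (Decode). It then unencodes each row by single-qubit measurements, as follows.

Choose an information set $I_0$ for the space of $X$ stabilizers, and extend it to an information set $I_0\sqcup I_1$ for $\ker H_Z$. Label each logical coset by the values on $I_1$ of its unique element that vanishes on $I_0$. Measuring $I_0$ in the $Z$ basis, and the qubits outside $I_0\cup I_1$ in the $X$ basis, leaves the logical state on $I_1$ up to a known Pauli operator. The member applies all Pauli corrections and moves these qubits to the output slots.

These $O(1)$ gate rounds hit only $O(\delta n)$ members. Every other member whose rows arrived with at most $\beta m$ errors unencodes perfectly. At each of the remaining $\tilde O(\delta n)$ members, the result is some linear operator on that member's output qubits. It affects one symbol of each block. ∎

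### 5.3 Instructions on registers

Consider two encodings of $k$ qubits. Each is either a register or $8f$ product-code blocks with unused logical bits set to zero. The state $\sum_v|\bar v\rangle|\bar v\rangle$ joining them is $|V\rangle$ for a simple $V$. This stays true if the logical bits on one side are permuted.

To *teleport*, apply transversal CNOTs from the input to the first half of this resource. Measure the input in the $X$ basis and that half in the $Z$ basis. Decode the outcomes and apply the logical Pauli correction to the second half. Teleportation has two properties.

- **(a)** If the measured words have fewer than $t/2$ errors each, the logical Bell measurement is decoded correctly. The output is then correct with $\tilde O(\delta n)$ errors per block. Input errors are not passed on.
- **(b)** For an arbitrary input, the output lies in the span of code states with $\tilde O(\delta n)$ errors per block. Indeed, the second half of the resource has this property, and afterwards it undergoes only faults and a logical Pauli operator.

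We obtain the following instructions. Each takes $\tilde O(1)$ rounds and $O(1)$ resources.

1. **Prepare a basis state.** Use the resource $|\bar0\rangle$ and a logical Pauli operator.
2. **Measure.** Measure all qubits, decode, and prepare the observed basis state.
3. **Rotate the $k$ logical qubits cyclically.** Teleport through the permuted resource. Rotation by zero is called a *refresh*.
4. **Apply $H$ to all logical qubits.** The space
$$V=\{(\mathrm{enc}(v,r),z):\mathrm{enc}^{\mathsf T}z=(v,0)\}$$
is simple. Applying $H$ to every qubit of its second block turns $|V\rangle$ into $\sum_{v,u}(-1)^{v\cdot u}|\bar v\rangle|\bar u\rangle$. Teleport through this state.
5. **Apply Toffoli bitwise to three registers.** Teleport the controls into product codes of degree $n/4$, and the target into product codes of degree $n/2$. Each member applies $(x,y,z)\mapsto(x,y,z+xy)$ to its symbols, using $O(f^3)$ Toffoli gates per triple. The product of two control polynomials has degree less than $n/2$ and the required values on $\Lambda$, so it moves the target to the correct coset. Errors stay at their members. Teleport back.

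Bitwise $X$ and $Z$ are logical Pauli operators. Bitwise CNOT and SWAP follow from Toffoli with an all-ones register.

### 5.4 Space and permutations

Give the committee $R=\lceil q/k\rceil+12$ data registers and $\lceil q/(nL)\rceil$ slots of workspace. Then

$$q\le nw=nfR+n\lceil q/(nL)\rceil\le\big(1+O(1/L)\big)q .$$

The workspace has at least $n^2/L$ slots, far more than one use of Lemma 5 requires. By running that lemma side by side, we can apply an instruction to a fraction $L^{-O(1)}$ of the registers at once. So $\tilde O(1)$ batches serve all registers. Outputs are swapped back into the data slots.

The committee can also apply any permutation to its $Rk$ logical qubits in $\tilde O(1)$ rounds. Number these qubits consecutively, register by register. Batcher's merge-exchange network [24, Algorithm 5.2.2M] writes the permutation as $O(L^2)$ layers. Each layer swaps some disjoint pairs $(i,i+d)$ with a common $d$. Split these pairs into two classes, according to whether $(i\bmod k)+(d\bmod k)\ge k$. Within a class, each register has a single partner register, at a fixed offset.

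Prepare a scratch register, and mask registers that mark the positions to be exchanged. Three bitwise Toffolis swap two registers on the marked positions. Now do the following:

1. Swap the marked source qubits into the scratch register.
2. Rotate the scratch register by $d\bmod k$.
3. Swap it with the partner register on the rotated mask.
4. Rotate it back and repeat step 1.

This exchanges the required pairs and restores the scratch register. It also works when a register is its own partner, because the pairs are disjoint.

### 5.5 All committees together

First normalize the program to be simulated. Enlarge each site from $q$ to $Rk$ qubits, divided into $R$ logical registers. Allow three kinds of rounds: permutations inside sites, bitwise operations on whole registers, and shifts of whole registers.

Any round of $\mathsf M(G,q,\theta)$ becomes three such rounds. Sort the qubits by their role, fill incomplete registers with spare qubits, act, and undo the sorting. There are at most 12 roles, and spare qubits interact only with each other. So the normalized machine with fault rate $\theta/3$ simulates $\mathsf M(G,q,\theta)$.

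Let committee $x$ hold the registers of site $x$. We simulate each normalized round by an *epoch*, which ends by refreshing every register. A shift of registers is a single shift of the corresponding slots. Epoch 0 prepares all registers in $|\bar0\rangle$. All committees follow the same timetable of instruction types, idling when necessary. An epoch has $\tau=\tilde O(1)$ rounds.

Each instruction outputs blocks with $\tilde O(\delta n)$ errors, and a waiting block gains at most $2f\delta n$ errors per round. Hence there is an $e_0=\tilde O(\delta n)$ such that the following hold for a committee that is never exceptional during an epoch.

- **(A)** If the registers it processes start with at most $e_0$ errors, it applies the intended logical operator, and they end with at most $e_0$ errors.
- **(B)** Whatever their initial state, its registers end in the span of code states with at most $e_0$ errors.

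Property (B) follows from (b) and the final refresh. For (A), every word to be decoded has $\tilde O(\delta n)$ errors. We fix $c$ large enough that this number and $e_0$ are less than $t/2$. Then (a) applies.

Now fix all outcomes and Pauli faults. Let $B_j$ be the set of committees that are exceptional at some time in epoch $j$, so $|B_j|\le2\tau\varphi|G|$. Let $F_j$ be $B_{j-1}\cup B_j$, together with its translate if round $j$ is a shift. With $\varphi=\theta L^{-c}$ and $c$ large,

$$|F_j|\le8\tau\varphi|G|\le\theta|G|/3 .$$

Call a linear map from a logical register to its block *clean* if it is the encoding followed by at most $e_0$ symbol errors. We claim that after epoch $j$ the state is a linear combination of vectors

$$\Big(\bigotimes_r V_r\Big)\psi\ \otimes\ \omega. \tag{3}$$

Here $r$ runs over all registers, and $\omega$ is a workspace vector. The vector $\psi$ is a branch of the first $j$ normalized rounds, with the reported logical outcomes and with the faults of round $i$ supported on $F_i$. The map $V_r$ is clean outside $B_j$, and is an arbitrary linear map in $B_j$.

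The claim holds for $j=0$. For the inductive step, there are three kinds of committee.

- Outside $F_j$, the committee processes only clean registers, so (A) gives the intended operator followed by clean maps.
- In $F_j\setminus B_j$, property (B) shows that the resulting map is a linear combination of clean maps preceded by arbitrary logical operators on the site.
- In $B_j$, the resulting map is arbitrary. Any linear map is a sum of tensor products over registers and workspace.

So at sites of $F_j$ the intended operator $A$ is replaced by an arbitrary one. Since $A\ne0$, every operator on the site is a linear combination of operators $EAE'$. These are admissible faults, and the claim follows.

It remains to define $D$. On each register, write a basis word uniquely as $y=e+\mathrm{enc}(v,r)$. Here $e$ is a representative of $y+W$ determined by the syndrome, and is the Reed–Solomon correction whenever one of weight less than $t/2$ exists. Map $|y\rangle$ to $|v\rangle|e,r\rangle$. Then Fourier transform $r$, which gives the phase syndrome, and apply the corresponding logical $Z$ correction to $v$. Put $e$, the phase syndrome and the workspace in $\mathcal J$.

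This is the usual coherent CSS decoder, and $\mathrm{dec}(y)=v$ is computable in polynomial time. It turns a clean map into the identity tensored with a vector of $\mathcal J$. The other maps in (3) become operators on the sites of $B_T$, where $T$ is the last round. These are absorbed into the last fault, because $B_T\subseteq F_T$. Thus $D\,\mathrm{Out}(P')\subseteq\mathrm{Out}(P)\otimes\mathcal J$. ∎

## 6. Proof of Proposition 4

Without the running-time bounds, (Decode) and (Prepare) follow directly from linear distance and constant soundness. To obtain polynomial time, we give an algorithmic form of the local-to-global and duality arguments of Dinur, Lin and Vidick [5].

We use the complexes of Chen, Huang, Liu and Tang [7], in dimension 6 with the code in degree 3. See also Gay and Jeronimo [6].

For a cell $\sigma$ of a 6-dimensional cubical complex $X$, let $\Omega_\sigma$ be the set of 6-cells containing it. Suppose each 5-cell $\tau$ carries a linear code on $\Omega_\tau$. Let $\mathcal F(\sigma)$ be the space of functions on $\Omega_\sigma$ that restrict to codewords on all 5-cells containing $\sigma$. Define $\mathcal F^\perp$ in the same way from the dual codes. In characteristic two, summing restrictions gives a cochain complex

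$$C^j(\mathcal F)=\bigoplus_{\dim\sigma=j}\mathcal F(\sigma)$$

with differential $d$. Its dual is $C_j(\mathcal F)$, with differential $\partial$. Put $\|x\|=\sum_{\sigma:\,x(\sigma)\ne0}|\Omega_\sigma|$.

**Cited construction [7].** There is a $\rho>0$ such that for every $\lambda_0>0$ there are a finite field $\mathbb K$ of characteristic two, degrees $D_1,\dots,D_6$, and a polynomial-time computable infinite family of such complexes and codes over $\mathbb K$, with the following properties.

1. Vertices are coloured by $\{0,1\}^6$, and an edge in direction $i$ flips coordinate $i$. Each vertex has $D_i$ such edges. Edges in distinct directions at a vertex span a unique cell. Between two adjacent colour classes, the edges form a bipartite graph whose normalized second eigenvalue is at most $\lambda_0$.
2. Up to rescaling coordinates, the complex on the cells containing $\sigma$ is a tensor product of two-term complexes $[C_i\hookrightarrow\mathbb K^{D_i}]$, one for each direction not in $\sigma$.
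3. For both $\mathcal F$ and $\mathcal F^\perp$, let $x$ be a cochain of degree less than 6, supported on the cells containing a vertex $v$. Then some $y$ supported on these cells satisfies $\rho\|x+dy\|\le\|dx\|$.
4. $\dim H^3(\mathcal F)=\Omega(|X|)$.

These are the geometric, local and rate estimates from which [7] deduces its main theorem. The ratios $D_i/D_j$ are bounded independently of $\lambda_0$, so the choice of weight normalization in item 3 affects only $\rho$. The complexes are congruence quotients of a fixed product of trees, and the levels can be chosen so that consecutive sizes are polynomially related.

Fix $\lambda_0=\rho/12$. From now on, $\|x\|$ and the Hamming weight $|x|$ agree up to constant factors.

**Lemma 6.** There is a $\beta_0>0$ such that, for $1\le j\le5$, every cocycle $x\in C^j(\mathcal F)$ with $|x|\le\beta_0|X|$ can be written in polynomial time as $x=dy$ with $|y|=O(|x|)$. The same holds for cycles in $C_j(\mathcal F)$, with $\partial$ in place of $d$.

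*Proof for cocycles.* As long as possible, decrease $\|x\|$ by adding the coboundary of a cochain supported on the cells containing one vertex. There are $O(|x|)$ steps, each using $O(1)$ cells. It suffices to show that the final cocycle, again called $x$, is zero.

Let $x_v$ be its part on the cells containing $v$, and put $u(v)=\|x_v\|$. No further step is possible, so item 3 gives $\rho u(v)\le\|dx_v\|$.

Suppose $dx_v$ is nonzero on a cell $\tau$. Since $dx=0$, the cochain $x$ is nonzero on a facet $\sigma$ of $\tau$ that does not contain $v$. This facet contains the other end of an edge of $\tau$ at $v$, in some direction $i$. The edge and $\sigma$ determine $\tau$, and $|\Omega_\tau|=|\Omega_\sigma|/D_i$. Hence, pointwise,

$$\rho u\le\sum_{i=1}^6M_iu,$$

where $M_i$ averages over the neighbours in direction $i$.

Suppose $u$ is supported on at most a fraction $\mu$ of each colour class. Its projection onto the functions constant on colour classes has norm at most $\sqrt\mu\,\|u\|_2$. By item 1,

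$$\rho\|u\|_2\le6(\lambda_0+\sqrt\mu)\|u\|_2 .$$

For small $\beta_0$ we have $\sqrt\mu<\rho/12$, so $u=0$. The same proof applies to $\mathcal F^\perp$.

*Proof for cycles.* Form the double complex

$$\mathcal D=\bigoplus_{\sigma\subseteq\tau}\mathcal F(\tau)^*,$$

graded by $\dim\tau-\dim\sigma$. One differential, $d'$, enlarges $\sigma$ inside $\tau$. The other, $d''$, shrinks $\tau$ using the transposed restriction maps.

For fixed $\tau$, the $d'$-complex is the cochain complex of a cube with constant coefficients. Its only homology is $\mathcal F(\tau)^*$, at $\dim\sigma=0$. For fixed $\sigma$, item 2 shows that the only homology of the $d''$-complex is $\mathcal F^\perp(\sigma)$, at $\dim\tau=6$. We obtain chain maps

$$\iota_1:C_j(\mathcal F)\to\mathcal D_j,\qquad \iota_2:C^{6-j}(\mathcal F^\perp)\to\mathcal D_j .$$

For each $\tau$, choose a projection $p$ onto the $d'$-homology and a contracting homotopy $h$ of a complementary subcomplex, with $h\iota_1=0$, $ph=0$ and $h^2=0$. By the homological perturbation lemma [25], $p\sum_i(d''h)^i$ is a homotopy inverse of $\iota_1$, with homotopy $h\sum_i(d''h)^i$. The sums have at most seven terms, because $d''h$ lowers $\dim\tau$. So these maps have bounded row and column weights. Exchanging $d'$ and $d''$ gives the same conclusion for $\iota_2$.

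Composing, we obtain sparse chain maps $\Phi:C_j(\mathcal F)\to C^{6-j}(\mathcal F^\perp)$ and $\Psi$ in the reverse direction, and a sparse map $h'$, with

$$\Psi\Phi=1+\partial h'+h'\partial .$$

If $x$ is a small cycle, then $\Phi x$ is a small cocycle. The first part of the proof finds a small $y$ with $dy=\Phi x$. Then $x=\partial(\Psi y+h'x)$, as required. ∎

To finish, choose binary bases of the spaces $\mathcal F(\sigma)$ and put the qubits in degree 3. Take $H_Z=d:C^3\to C^4$ and $H_X=\partial:C_3\to C_2$. The checks are sparse, and item 4 gives constant rate. We describe the algorithms for $H_Z$. Those for $H_X$ use cycles in degrees $3,2,1$ in place of cocycles in degrees $3,4,5$. Take $\beta$ sufficiently small.

**(Decode).** Apply Lemma 6 to $de$, obtaining $e'$ with $de'=de$ and $|e'|=O(|e|)$. Then $e+e'$ is a small cocycle, so it is a coboundary, that is, a stabilizer.

**(Prepare).** Given $s=dx+e$, apply Lemma 6 to $ds=de$, obtaining $e'$ with $de'=de$ and $|e'|=O(|e|)$. The small cocycle $e+e'$ equals $dz$ for some $z$ with $|z|=O(|e|)$. Hence $s+e'=d(x+z)$. Solve $dx'=s+e'$ by Gaussian elimination. Then $x+x'\in z+\ker d$.

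This proves Proposition 4 and completes the proof of Theorem 1. ∎
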